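\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\power}{\mathscr{P}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\bv}[1]{[\![#1]\!]}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
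\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\GMP}{\mathsf{GMP}}
\newcommand{\GMPiu}{\mathsf{GMP}^{\mathrm{iu}}}
\newcommand{\TP}{\mathsf{TP}}
\newcommand{\AP}{\mathsf{AP}}
\newcommand{\wKH}{\mathsf{wKH}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\OCA}{\mathsf{OCA}}
\newcommand{\ZFC}{\mathsf{ZFC}}

\begin{document}

\title{Guessing models and trees in ccc extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Honzik, Lambie-Hanson and Stejskalov\'a proved that the guessing model principle $\GMP$ survives the addition of Cohen reals. We prove that it survives every $\sigma$-centered forcing and every finite support iteration of such forcings, with an analogue for centered forcings at larger cardinals. Under forcing axioms we treat all ccc forcings: Martin's Maximum implies that none of them adds a weak Kurepa tree, and $\PFA$ implies that none of them adds a special $\omega_2$-Aronszajn tree.

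In the other direction, we construct a model of $\GMP$ over which a ccc forcing adds an $\omega_2$-Aronszajn tree. This solves the problem of whether the tree property at $\omega_2$ can consistently be destroyed by a ccc forcing.
\end{abstract}

\keywords{Guessing models; the tree property; weak Kurepa trees; ccc forcing; indestructibility}
\subjclass[2020]{03E35, 03E55, 03E57}
\maketitle

\tableofcontents

\section{Introduction}

Suppose that there are no $\omega_2$-Aronszajn trees and no weak Kurepa trees. Can a ccc forcing create one? Honzik, Lambie-Hanson and Stejskalov\'a \cite{HLS} approached this question through the guessing model principle $\GMP$, a consequence of $\PFA$ which excludes both kinds of trees. Their main theorem says that $\GMP$ still holds after adding any number of Cohen reals, and that under $\GMP$ no $\sigma$-centered forcing adds a weak Kurepa tree. They asked whether, over models of $\GMP$, the tree property and $\GMP$ itself are preserved by all $\sigma$-centered forcings, or even by all ccc forcings \cite[Section 5, Questions (1) and (4)]{HLS}.

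The closest later results concern Kurepa trees:

\begin{itemize}
\item Lambie-Hanson and Stejskalov\'a \cite{LS} found a model of $\GMP$ over which a Suslin tree adds a Kurepa tree. So a ccc forcing can destroy $\GMP$.
\item The same paper shows, without assuming $\GMP$, that the non-existence of weak Kurepa trees is preserved by $\sigma$-centered forcings.
\item A preprint of Mohammadpour \cite{Moh} gives, from a Mahlo cardinal, a particular model over which no ccc forcing adds a weak Kurepa tree.
\end{itemize}

For the tree property at $\omega_2$ there are partial indestructibility results over the Mitchell model \cite{Ung,HS}. Whether a ccc forcing can ever destroy it is stated as an open problem in \cite{HLS} and again in \cite{LS}. See \cite{Hon} for a survey.

Our first result extends the main theorem of \cite{HLS}, and answers the $\sigma$-centered halves of the two questions above.

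\begin{thmA}
$\GMP$ is preserved by every $\sigma$-centered forcing, and by every finite support iteration of $\sigma$-centered forcings, of any length. In particular, over a model of $\GMP$ no such forcing adds an $\omega_2$-Aronszajn tree or a weak Kurepa tree.
\end{thmA}

With forcing axioms in place of $\GMP$, we can deal with arbitrary ccc forcings.

\begin{thmB}
Martin's Maximum implies that no ccc forcing adds a weak Kurepa tree. $\PFA$ implies that no ccc forcing adds a special $\omega_2$-Aronszajn tree.
\end{thmB}

By \cite{LS}, $\GMP$ is not enough for the first statement. Our last result shows that the conclusion of Theorem A about Aronszajn trees also fails for general ccc forcings.

\begin{thmC}
If there is a supercompact cardinal, then in a generic extension $\GMP$ holds and some ccc forcing of size $\omega_2$ adds an $\omega_2$-Aronszajn tree. If $\GMP$ is replaced by the tree property at $\omega_2$, a weakly compact cardinal suffices.
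\end{thmC}

The weakly compact cardinal is optimal, since it is needed for the tree property alone.

Theorems A, B and C are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C} respectively. Section \ref{sec:open} lists what remains open.

\subsection{Preliminaries}

For a regular $\mu$, $\TP(\mu)$ says that there are no $\mu$-Aronszajn trees, and $\wKH(\mu)$ says that some tree of height and size $\mu$ has at least $\mu^+$ cofinal branches. A \emph{weak Kurepa tree} is a witness to $\wKH(\omega_1)$. As in \cite{HLS}, a forcing is called \emph{$\kappa^+$-centered} if it is a union of $\kappa$ many centered sets, so that $\omega_1$-centered means $\sigma$-centered. We only need that each finite subset of a centered set has a lower bound in the forcing.

The \emph{approachability property} $\AP_{\omega_1}$ says that there are a sequence $\langle a_\xi \mid \xi<\omega_2\rangle$ of bounded subsets of $\omega_2$ and a club $E\sub\omega_2$ such that each $\delta\in E$ of cofinality $\omega_1$ has a cofinal subset of order type $\omega_1$ whose proper initial segments all lie in $\{a_\xi \mid \xi<\delta\}$. It is well known to follow from the existence of a special $\omega_2$-Aronszajn tree.

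Throughout, $\theta$ is a regular cardinal, and $\delta_N=N\cap\omega_1$ for a model $N$. We write $\MM$ for Martin's Maximum. We use the following results.

\begin{fact}\label{f:basic}
\leavevmode
\begin{enumerate}
\item \cite{Tod} $\PFA$ implies $\OCA$: every open graph on a separable metric space either has an uncountable complete subgraph or is countably chromatic.
\item \cite[proof of Theorem 2.53]{Woo} Assume $\PFA$. If $\Q$ is proper, $\theta$ is large enough and $x\in H(\theta)$, then there are $M\prec H(\theta)$ of size $\omega_1$ with $\omega_1\cup\{x,\Q\}\sub M$ and a filter on $\Q$ which meets $D\cap M$ for every dense set $D\in M$.
\item \cite{FJ} Assume $\MM$ and let $\theta\ge\omega_2$. Suppose $\cS\sub[H(\theta)]^\omega$ is projective stationary, i.e.\ $\{N\in\cS \mid \delta_N\in S\}$ is stationary for each stationary $S\sub\omega_1$. Then $\cS$ contains a continuous increasing $\in$-chain of length $\omega_1$.
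\item \cite{Mag} If $\kappa$ is supercompact, $\theta>\kappa$ and $x\in H(\theta)$, then there is $X\prec H(\theta)$ of size $<\kappa$ such that $x\in X$, $X\cap V_\kappa=V_\beta$ for an inaccessible $\beta$, and the transitive collapse of $X$ is $H(\bar\theta)$ for a regular $\bar\theta$.
\end{enumerate}
\end{fact}

\section{Preservation of the Guessing Model Principle by centered forcings}\label{sec:A}

\subsection{Guessing models}

\begin{definition}
Let $\mu$ be regular and uncountable, and let $M\prec H(\theta)$. A subset $d$ of an element of $M$ is \emph{$(\mu,M)$-approximated} if $d\cap z\in M$ for all $z\in M$ of size $<\mu$. It is \emph{$M$-guessed} if $d\cap M=e\cap M$ for some $e\in M$. The model $M$ is
\begin{enumerate}
\item \emph{$\mu$-guessing} if all $(\mu,M)$-approximated sets are $M$-guessed;
\item \emph{$\mu$-internally unbounded} if each subset of $M$ of size $<\mu$ is included in an element of $M$ of size $<\mu$.
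\end{enumerate}
$\GMPiu(\mu)$ says that for every $\theta\ge\mu^+$, the models with both properties are stationary in $\power_{\mu^+}(H(\theta))$.
\end{definition}

The principle $\GMP_{\kappa^{++}}$ of \cite{HLS} asks instead that $\kappa^{<\kappa}=\kappa$ and that, for every $\theta\ge\kappa^{++}$, the $\kappa^+$-guessing models closed under sequences of length $<\kappa$ be stationary in $\power_{\kappa^{++}}(H(\theta))$. The principle $\GMP$ is $\GMP_{\omega_2}$. It follows from $\PFA$ by Viale and Weiss \cite{VW}.

\begin{fact}\label{f:guess}
\leavevmode
\begin{enumerate}
\item $\GMP_{\kappa^{++}}$ implies $\GMPiu(\kappa^+)$. In particular, $\GMP$ is equivalent to $\GMPiu(\omega_1)$.
\item $\GMPiu(\mu)$ implies $\TP(\mu^+)$ and $\neg\wKH(\mu)$.
\item Suppose $M\prec H(\theta)$ is $\omega_1$-guessing, $|M|=\omega_1\sub M$, $\chi\in M$ is regular, and $H$ is $\Add(\omega,\chi)$-generic. Then $M[H]$ is $\omega_1$-guessing in $V[H]$.
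\end{enumerate}
\end{fact}

Item (1) is due to Krueger \cite{Kr:SCH}, in the general form given in \cite[Section 2.2]{HLS}. That lemma covers small subsets of $M\cap x$ for $x\in M$, so one applies it with $x=H(\theta)$ to a submodel $M$ of a larger $H(\theta')$. For (2), see the argument in \cite[Section 2.1]{HLS}, which does not need closure. Item (3) is the preservation theorem of \cite[Section 2.2]{HLS}.

\begin{remark}\label{r:routine}
We record two routine observations.

(1) Suppose $\P$ is $\mu$-cc, $G$ is $\P$-generic, and $\mu\cup\{\mu,\P\}\sub M\prec H(\theta)$. Then $M[G]\prec H(\theta)^{V[G]}$ and $M[G]\cap V=M$. If $M$ is $\mu$-internally unbounded, so is $M[G]$: a set of fewer than $\mu$ names from $M$ is covered by such a set in $V$, and hence by such a set in $M$.

(2) If $M\prec H(\theta')$ is $\mu$-guessing, $\theta>\mu$ and $H(\theta)\in M$, then $M\cap H(\theta)$ is $\mu$-guessing, and likewise for internal unboundedness. Moreover, if $|M|=\mu\sub M$, then $M\cap H(\theta)$ lies in every club of $\power_{\mu^+}(H(\theta))$ which belongs to $M$. So to verify the stationarity required by our principles, it is enough to find, for all large $\theta'$, suitable submodels of $H(\theta')$ containing any given parameter.
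\end{remark}

\subsection{A preservation theorem}

Reading a name along each centered piece of the forcing is an idea used by Gitik and Krueger \cite{GK} and in \cite[Section 3]{HLS}. Here it produces $\kappa$ many ground model sets. Some of them are guessed, but the sequence of guesses need not belong to the model. The main point is that one sufficiently large approximation identifies all the relevant guesses at once.

\begin{theorem}\label{th:centered}
Let $\kappa$ be an infinite cardinal and $\mu=\kappa^+$. Suppose that $M\prec H(\theta)$ is $\mu$-guessing and $\mu$-internally unbounded, $\mu+1\sub M$, and $\B\in M$ is a $\kappa^+$-centered complete Boolean algebra. If $G$ is $\B$-generic, then $M[G]$ is $\mu$-guessing in $V[G]$.
\end{theorem}

\begin{proof}
Fix in $M$ a sequence $\langle U_i \mid i<\kappa\rangle$ of ultrafilters whose union is $\B\setminus\{0\}$. As $M[G]$ has the same ordinals as $M$, it suffices to show that each $(\mu,M[G])$-approximated subset $d=\dot d^G$ of an ordinal $\lambda\in M$ is $M[G]$-guessed.

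Work in $V$. For a name $\dot g$ and $i<\kappa$, let
\[
\dot g^{(i)}=\{\alpha<\lambda \mid \bv{\alpha\in\dot g}\in U_i\}.
\]
Let $A$ be the set of all $i<\kappa$ for which $\dot d^{(i)}$ is $M$-guessed. For $i\in A$, choose $e_i\in M\cap\power(\lambda)$ with $e_i\cap M=\dot d^{(i)}\cap M$. For $i\notin A$, the set $\dot d^{(i)}$ is not $(\mu,M)$-approximated, so we can choose $z_i\in M\cap[\lambda]^{\le\kappa}$ with $\dot d^{(i)}\cap z_i\notin M$.

By internal unboundedness, there is a family $E\in M$ of at most $\kappa$ subsets of $\lambda$ which contains every $e_i$. Using internal unboundedness again, find $z\in M\cap[\lambda]^{\le\kappa}$ such that
\begin{itemize}
\item $z_i\sub z$ for all $i\notin A$;
\item distinct members of $E$ have distinct intersections with $z$.
\end{itemize}

Since $d\cap z\in M[G]$, there are $r\in G$ and a name $\dot g\in M$ with $r\Vdash\dot d\cap z=\dot g$. For $i<\kappa$, let $e'_i$ be the unique $e\in E$ with $e\cap z=\dot g^{(i)}$, if there is one, and let $e'_i=\emptyset$ otherwise. The sequence $\langle e'_i \mid i<\kappa\rangle$ is defined from parameters in $M$, so it belongs to $M$.

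Suppose $r\in U_i$. Then $\dot d^{(i)}\cap z=\dot g^{(i)}\in M$. The first property of $z$ gives $i\in A$. Since $z\sub M$, we have $e_i\cap z=\dot g^{(i)}$, and so $e'_i=e_i$. Thus
\begin{equation}\label{eq:guess}
r\in U_i\quad\text{implies}\quad e'_i\cap M=\dot d^{(i)}\cap M.
\end{equation}

In $V[G]$, let
\[
e=\{\alpha<\lambda \mid (\exists b\in G)(\forall i<\kappa)\,(b\in U_i\rightarrow\alpha\in e'_i)\}.
\]
Then $e\in M[G]$. Fix $\alpha\in\lambda\cap M$. If $\alpha\in d$, then by (\ref{eq:guess}) the condition $r\wedge\bv{\alpha\in\dot d}$ witnesses $\alpha\in e$. If $\alpha\notin d$ and $b\in G$, then $b\wedge r\wedge\bv{\alpha\notin\dot d}$ is non-zero, so it lies in some $U_i$. For this $i$ we have $b\in U_i$, and $\alpha\notin e'_i$ by (\ref{eq:guess}). Hence $\alpha\notin e$. Therefore $e\cap M[G]=d\cap M[G]$.
\end{proof}

\begin{corollary}\label{cor:centered}
Assume $\GMP_{\kappa^{++}}$, let $\mu=\kappa^+$, and let $\P$ be $\kappa^+$-centered. Then $\P$ forces $\GMPiu(\mu)$, and hence $\TP(\mu^+)$ and $\neg\wKH(\mu)$. If $\P$ adds no sequences of ordinals of length $<\kappa$, then it forces $\GMP_{\kappa^{++}}$. In particular, $\sigma$-centered forcings preserve $\GMP$.
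\end{corollary}

\begin{proof}
Apply Theorem \ref{th:centered} to the Boolean completion of $\P$, and use Fact \ref{f:guess} and Remark \ref{r:routine}. If $\P$ adds no short sequences, then $\kappa^{<\kappa}=\kappa$ is preserved. Moreover, if $M$ is closed under sequences of length $<\kappa$, then so is $M[G]$, because every such sequence of names from $M$ lies in $V$, and hence in $M$.
\end{proof}

Some extra hypothesis is needed for $\GMP_{\kappa^{++}}$ itself when $\kappa>\omega$, because a $\kappa^+$-centered forcing may collapse $\kappa$ or make it singular.

\subsection{Finite support iterations}

Long iterations of $\sigma$-centered forcings are not $\sigma$-centered, but they become so after adding enough Cohen reals. This lets us combine Theorem \ref{th:centered} with the theorem of \cite{HLS} and finish the proof of Theorem A.

\begin{theorem}\label{th:iteration}
Suppose that for some $\chi$, $\Add(\omega,\chi)$ forces that the ground model poset $\P$ is $\sigma$-centered. Then $\P$ preserves $\GMP$. This applies to every finite support iteration of $\sigma$-centered forcings.
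\end{theorem}

\begin{proof}
Note that $\P$ is ccc and that we may take $\chi$ regular. Let $\theta$ be large, and let $M\prec H(\theta)$ be $\omega_1$-guessing and $\omega_1$-internally unbounded, with $|M|=\omega_1\sub M$ and $\P,\chi\in M$. Let $G\times H$ be generic for $\P\times\Add(\omega,\chi)$, and put $M'=M[G]$. By Fact \ref{f:guess}(3), Remark \ref{r:routine}(1) and Theorem \ref{th:centered} applied in $V[H]$, the model $M'[H]=M[H][G]$ is $\omega_1$-guessing in $V[G][H]$. By Remark \ref{r:routine}, it is enough to deduce that $M'$ is $\omega_1$-guessing in $V[G]$.

Let $d\in V[G]$ be an $(\omega_1,M')$-approximated subset of an ordinal $\lambda\in M'$. Each countable subset of $\lambda$ in $M'[H]$ is covered by one in $M'$, so $d$ is $(\omega_1,M'[H])$-approximated. Hence there are a name $\dot e\in M'$ and a Cohen condition $s$ forcing over $V[G]$ that $\dot e$ and $d$ agree on $\lambda\cap M'$. The set
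\[
e=\{\alpha<\lambda \mid (\exists t\le s\cap M')\; t\Vdash\alpha\in\dot e\}
\]
belongs to $M'$. If $\alpha\in d\cap M'$, then $s$ witnesses $\alpha\in e$. If $\alpha\in e\cap M'$, then there is a witness $t\in M'$. Such a $t$ is compatible with $s$, so $\alpha\in d$. Thus $d$ is $M'$-guessed.

Now let $\P$ be a finite support iteration of length at most $\chi$ whose iterand $\dot\Q_\alpha$ is forced to be the union of centered sets $\dot\Q_{\alpha,n}$, $n<\omega$. By the usual induction on the length, densely many $p\in\P$ admit a function $n_p\colon\mathrm{supp}(p)\to\omega$ such that $p\rest\alpha\Vdash p(\alpha)\in\dot\Q_{\alpha,n_p(\alpha)}$ for all $\alpha\in\mathrm{supp}(p)$. Finitely many such conditions have a lower bound whenever their functions $n_p$ are compatible. The forcing $\Add(\omega,\chi)$ adds functions $g_k\colon\chi\to\omega$, $k<\omega$, such that each finite partial function from $\chi$ to $\omega$ is included in some $g_k$. The sets $\{p \mid n_p\sub g_k\}$ are centered and their union is dense, so $\P$ is $\sigma$-centered in the Cohen extension.
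\end{proof}

In particular, over any model of $\GMP$, the standard iteration for $\MA(\sigma\text{-centered})$ makes $\mathfrak p=2^\omega$ as large as desired and preserves $\GMP$.

\section{Preservation of the negation of the weak Kurepa Hypothesis by ccc forcings}\label{sec:B}

The proof of Theorem B has three steps. First, $\OCA$ provides a weak local substitute for $\sigma$-centeredness, which replaces the names for initial segments of branches by $\omega_1$ many ground model functions. Second, $\PFA$ provides a function $f$ which escapes these functions. It follows that on stationarily many levels, each branch can be forced to pass below $f$. Third, $\MM$ turns this information into an uncountable antichain.

\subsection{Names for countable sequences}

\begin{lemma}\label{l:OCA}
Assume $\OCA$. Let $\B$ be a ccc complete Boolean algebra, $i<\omega_1$, $\gamma\in\{\omega_1,\omega_2\}$, and let $\dot g$ be a name for a function from $i$ to $\gamma$. There is a countable set $\cH(\dot g)$ of functions from $i$ to $\gamma$ with the following property. For each non-zero $p\in\B$ there is $h\in\cH(\dot g)$ such that for all $j<i$ and $a<\gamma$,
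\[
p\Vdash\dot g(j)\le a\ \text{ implies }\ h(j)\le a,
\qquad
p\Vdash\dot g(j)\ge a\ \text{ implies }\ h(j)\ge a.
\]
\end{lemma}

\begin{proof}
Let $A$ be the set of all values $\bv{\dot g(j)\le a}$ and $\bv{\dot g(j)\ge a}$, for $j<i$ and $a<\gamma$. Each $\dot g(j)$ has countably many possible values, so $A$ is countable. For $p\neq0$ let $A_p=\{b\in A \mid p\le b\}$. Consider the set of all $A_p$ as a subspace of $2^A$, and join $A_p$ to $A_q$ if $b\wedge b'=0$ for some $b\in A_p$ and $b'\in A_q$. This graph is open and has no loops. If $A_p$ and $A_q$ are joined, then $p\wedge q=0$, so there is no uncountable complete subgraph.

By $\OCA$, the space is a union of countably many non-empty independent sets. Taking the union of each of them, we get sets $L_n\sub A$, $n<\omega$, such that any two members of $L_n$ have non-zero meet, $1\in L_n$, and each $A_p$ is included in some $L_n$. Let $h_n(j)$ be the least $a$ with $\bv{\dot g(j)\le a}\in L_n$, and let $\cH(\dot g)=\{h_n \mid n<\omega\}$.

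Suppose $A_p\sub L_n$. The first implication holds for $h_n$ by minimality. If $p\Vdash\dot g(j)\ge a$, then $\bv{\dot g(j)\ge a}$ and $\bv{\dot g(j)\le h_n(j)}$ both lie in $L_n$. They are therefore compatible, and $h_n(j)\ge a$.
\end{proof}

\subsection{Escaping functions}

Let $\Q$ be Todorcevic's $\in$-collapse: the set of finite $\in$-chains of countable elementary submodels of $H(\omega_2)$, ordered by reverse inclusion. Recall its basic property. If $\theta$ is large, $N\prec H(\theta)$ is countable and $p\in\Q\cap N$, then $p\cup\{N\cap H(\omega_2)\}$ is a condition; and for each $q$ below it, $q\cap N$ is a condition in $N$ all of whose extensions in $N$ are compatible with $q$. So $\Q$ is proper. It forces that $H(\omega_2)^V$ has size $\omega_1$ and that $\omega_2^V$ has cofinality $\omega_1$.

A family $\cC\sub\power(A)$ has \emph{finite character} if a subset of $A$ lies in $\cC$ exactly when all its finite subsets do. The next lemma is a variation on Mitchell's proof of the approximation property \cite{Mit}. Another variation is used in \cite{Moh}.

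\begin{lemma}\label{l:cover}
Let $\cC\sub\power(A)$ have finite character, and let $H$ be $\Q$-generic. Suppose that in $V[H]$, $D\sub A$ and each countable subset of $D$ is included in a member of the ground model family $\cC$. Then $D$ is included in a member of $\cC$.
\end{lemma}

\begin{proof}
Let $p$ force the hypothesis about $\dot D$, and let $N\prec H(\theta)$ be countable with $p,\dot D,A,\cC\in N$. Choose $q\le p\cup\{N\cap H(\omega_2)\}$ and $K\in\cC$ with $q\Vdash\dot D\cap N\sub K$. The set
\[
K^*=\{a\in A \mid (\exists r\le q\cap N)\; r\Vdash a\in\dot D\}
\]
is in $N$. If $a\in K^*\cap N$, then there is a witness $r\in N$. It is compatible with $q$, so $a\in K$. Thus all finite subsets of $K^*$ which lie in $N$ belong to $\cC$. By elementarity and finite character, $K^*\in\cC$. Finally, $q\cap N$ extends $p$ and forces $\dot D\sub K^*$.
\end{proof}

We now follow the collapse by a ccc forcing which adds an absolute witness. This is the pattern of Baumgartner's proof of $\TP(\omega_2)$ from $\PFA$, and of \cite{VW}.

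\begin{lemma}\label{l:escape}
Assume $\PFA$.
\begin{enumerate}
\item Let $\cH$ be a set of at most $\omega_1$ functions from countable ordinals to $\omega_1$. There is $f\colon\omega_1\to\omega_1$ such that each uncountable $C\sub\omega_1$ has a countable subset which is included in none of the sets
\[
\{j\in\dom(h) \mid h[j]\sub j\text{ and }f(j)\le h(j)\},\qquad h\in\cH.
\]
\item For $\xi<\omega_2$, let $\cH_\xi$ be a set of at most $\omega_1$ functions from countable ordinals to $\omega_2$, and let $E\sub\omega_2$ be a club. There are $\delta\in E$ and an increasing continuous cofinal $f\colon\omega_1\to\delta$ such that each uncountable $C\sub\omega_1$ has a countable subset which is included in none of the sets
\[
\{j\in\dom(h) \mid f(j)=h(j)\},\qquad h\in\textstyle\bigcup_{\xi<\delta}\cH_\xi.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We prove both parts together. In each case we choose in $V$ a family $\cS\sub\power(\omega_1\times\omega_2)$ of finite character, and in the extension $V[H]$ by $\Q$ a function $f\colon\omega_1\to\omega_2^V$, such that
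\[
I_K=\{j<\omega_1 \mid (j,f(j))\in K\}\ \text{ is countable for every }K\in\cS.
\]

For (1), let $\cS$ consist of all $K\sub\omega_1\times\omega_1$ such that $b<j'$ whenever $(j,b),(j',b')\in K$ and $j<j'$. Let $f\colon\omega_1\to\omega_1$ eventually dominate all ground model functions, of which there are only $\omega_1$ in $V[H]$. If $\dom(K)$ is countable, so is $I_K$. Otherwise $K$ lies below the graph of the ground model function $j\mapsto\min(\dom(K)\setminus(j+1))$, and again $I_K$ is countable.

For (2), let $\cS$ consist of all partial functions from $\omega_1$ to $\omega_2$, and let $f$ be increasing, continuous and cofinal in $\omega_2^V$. Each $K\in\cS$ has bounded range, so $I_K$ is countable.

In $V[H]$, write $I_\sigma=\bigcup_{K\in\sigma}I_K$ for finite $\sigma\sub\cS$. Let $\R$ consist of the triples $(w,\sigma,n)$, where $w$ is a finite partial function from $\omega_1$ to $\omega$, $\sigma\sub\cS$ is finite, and $n<\omega$. Put $(w',\sigma',n')\le(w,\sigma,n)$ if $w'\supseteq w$, $\sigma'\supseteq\sigma$, $n'\ge n$, and $w'(j)\ge n$ for all $j\in I_\sigma\cap\dom(w')\setminus\dom(w)$. Then $\R$ adds a function $w\colon\omega_1\to\omega$ which is finite-to-one on each $I_K$.

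We check that $\R$ is ccc. Suppose $\{(w_\nu,\sigma_\nu,n_\nu) \mid \nu<\omega_1\}$ is an antichain. We may assume that all $\sigma_\nu$ have the same size $m$, and that the domains of the $w_\nu$ form a $\Delta$-system on whose root the $w_\nu$ agree. Let $u_\nu$ be $\dom(w_\nu)$ minus the root. As each $I_{\sigma_\nu}$ is countable, we may also assume that $u_{\nu'}\cap I_{\sigma_\nu}=\emptyset$ for $\nu<\nu'$. Incompatibility then gives
\begin{equation}\label{eq:meet}
u_\nu\cap I_{\sigma_{\nu'}}\neq\emptyset\quad\text{for all }\nu<\nu'.
\end{equation}
In $V$, let $\cC$ consist of those families of finite subsets of $\omega_1\times\omega_2$ for which there are $K_1,\dots,K_m\in\cS$ whose union meets every member of the family. The set $\cS$ is closed in $2^{\omega_1\times\omega_2}$, and meeting a given finite set is a closed condition. So $\cC$ has finite character, by the compactness of $\cS^m$. By (\ref{eq:meet}), each countable subset of $D=\{f\rest u_\nu \mid \nu<\omega_1\}$ is included in a member of $\cC$. By Lemma \ref{l:cover}, so is $D$. Hence a single $I_\sigma$ meets all of the pairwise disjoint sets $u_\nu$, although it is countable. This is a contradiction.

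Apply Fact \ref{f:basic}(2) to the proper forcing $\Q*\dot\R$, with a model $M$ containing all the objects and names above. From now on, $f$ and $w$ denote the functions on $\omega_1$ which the resulting filter decides, and $I_K$ is computed from this $f$. For $K\in\cS\cap M$ and $n<\omega$, the filter contains a condition which decides the finite set $\{j\in\dot I_K \mid \dot w(j)=n\}$. So $w$ is finite-to-one on $I_K$. Given an uncountable $C\sub\omega_1$, take a countably infinite subset of $C$ on which $w$ is constant. It is included in no $I_K$ with $K\in\cS\cap M$.

In (1), for each $h\in\cH$ the set $\{(j,b) \mid j\in\dom(h),\ h[j]\sub j,\ b\le h(j)\}$ lies in $\cS\cap M$, and we are done. In (2), let $\delta=M\cap\omega_2$. Then $\delta\in E$, and $\cH_\xi\sub\cS\cap M$ for $\xi<\delta$. The function $f$ is increasing and maps into $\delta$. For each $\xi<\delta$, the filter decides the least $j$ with $\dot f(j)>\xi$, and this $j$ is not a limit ordinal. So $f$ is continuous and cofinal in $\delta$.
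\end{proof}

\subsection{A preservation theorem}

The only use of $\MM$ beyond $\PFA$ is the following form of Chang's Conjecture. Its proof is the familiar argument with maximal models, as in the derivations of saturation from reflection (cf.\ \cite{FMS,FJ}).

\begin{lemma}\label{l:chang}
Assume $\MM$. Let $S_\alpha\sub\omega_1$ be stationary for $\alpha<\omega_2$, and let $c\colon[\omega_2]^2\to\omega_1$. There are $i<\omega_1$ and an uncountable $I\sub\omega_2$ such that $i\in S_\alpha$ and $c(\alpha,\beta)<i$ for all distinct $\alpha,\beta\in I$.
\end{lemma}

\begin{proof}
Suppose not. For $\theta\ge\omega_3$, a countable $N\prec H(\theta)$ and $\alpha<\omega_2$, let
\[
N(\alpha)=\{g(\alpha) \mid g\in N\text{ is a function with domain }\omega_2\}.
\]
Then $N\cup\{\alpha\}\sub N(\alpha)\prec H(\theta)$. Call $N$ \emph{maximal} if there is no $\alpha\in\omega_2\setminus N$ with $\delta_{N(\alpha)}=\delta_N\in S_\alpha$. This depends only on $N\cap H(\omega_3)$.

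The maximal submodels of $H(\omega_3)$ form a projective stationary set. To see this, let $\mathcal D\sub[H(\omega_3)]^\omega$ be a club and $S\sub\omega_1$ be stationary. For a large $\theta$, take a countable $N\prec H(\theta)$ with $\mathcal D,c\in N$ and $i=\delta_N\in S$. As long as the current model is not maximal, adjoin a witness $\alpha$ to it, taking unions at limit stages. If this continued for $\omega_1$ steps, the witnesses would form a set $I$ as in the lemma. So we reach a countable maximal model $N'\supseteq N$ with $\delta_{N'}=i$, and $N'\cap H(\omega_3)\in\mathcal D$.

By Fact \ref{f:basic}(3), there is a continuous $\in$-chain $\langle N_i \mid i<\omega_1\rangle$ of maximal models. Fix $\alpha\in\omega_2\setminus\bigcup_iN_i$. For club many $i$ we have $\delta_{N_i(\alpha)}=\delta_{N_i}=i$. Any such $i$ in $S_\alpha$ contradicts the maximality of $N_i$.
\end{proof}

\begin{theorem}\label{th:MM}
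$\MM$ implies that $\neg\wKH(\omega_1)$ holds in every ccc extension.
\end{theorem}

\begin{proof}
Otherwise, some ccc complete Boolean algebra $\B$ forces that $\dot T$ is a tree of height $\omega_1$ with underlying set $\omega_1$, and that $\dot b_\alpha$, $\alpha<\omega_2$, are distinct cofinal branches of $\dot T$. We write $\dot b_\alpha(j)$ for the node of $\dot b_\alpha$ on level $j$. It is a countable ordinal, and the inequalities below refer to the order of the ordinals.

For $t,i<\omega_1$, let $\dot g_{t,i}$ name the function on $i$ which lists the predecessors of $t$ by their levels, if $t$ is on level $i$, and which is constantly $0$ otherwise. Let $\cH=\bigcup_{t,i}\cH(\dot g_{t,i})$, using Lemma \ref{l:OCA}, and let $f$ be given by Lemma \ref{l:escape}(1). We claim that for each $\alpha<\omega_2$, the set
\[
S_\alpha=\{j<\omega_1 \mid \bv{\dot b_\alpha(j)<f(j)}\neq0\}
\]
is stationary.

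By the ccc there is $u\colon\omega_1\to\omega_1$ with $\Vdash\dot b_\alpha(j)\le u(j)$ for all $j$. If $S_\alpha$ is non-stationary, let $C$ be a club disjoint from it such that $u[j]\sub j$ for all $j\in C$. Given $i<\omega_1$, choose $p\neq0$ and $t$ with $p\Vdash\dot b_\alpha(i)=t$. Then $p\Vdash\dot g_{t,i}=\dot b_\alpha\rest i$. By Lemma \ref{l:OCA}, there is $h\in\cH$ with domain $i$ such that $h(j)\le u(j)$ for all $j<i$, and $h(j)\ge f(j)$ for all $j\in C\cap i$. So every $j\in C\cap i$ satisfies $h[j]\sub j$ and $f(j)\le h(j)$. As $i$ was arbitrary, this contradicts the choice of $f$, and the claim is proved.

By the ccc, there is $c\colon[\omega_2]^2\to\omega_1$ such that $\dot b_\alpha$ and $\dot b_\beta$ are forced to differ on all levels above $c(\alpha,\beta)$. Let $i$ and $I$ be given by Lemma \ref{l:chang}. For $\alpha\in I$, choose $t_\alpha<f(i)$ with $p_\alpha=\bv{\dot b_\alpha(i)=t_\alpha}\neq0$. Uncountably many of the $t_\alpha$ are equal, and the corresponding $p_\alpha$ form an uncountable antichain. This is a contradiction.
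\end{proof}

In particular, any ccc forcing for $\MA$ with large continuum preserves $\neg\wKH(\omega_1)$ over a model of $\MM$. This gives a different proof, from a stronger hypothesis, of the consistency result of \cite{Moh}.

The second half of Theorem B does not need Lemma \ref{l:chang}. For comparison, $\neg\AP_{\omega_1}$ is always preserved by $\sigma$-centered forcings \cite{GK}, and it is preserved by ccc forcings if there is a disjoint stationary sequence on $\omega_2$ (Krueger; see \cite{Hon}). Here the hypothesis is $\PFA$ alone.

\begin{theorem}\label{th:AP}
$\PFA$ implies that in every ccc extension $\AP_{\omega_1}$ fails, and hence there are no special $\omega_2$-Aronszajn trees.
\end{theorem}

\begin{proof}
Suppose a ccc complete Boolean algebra forces that $\langle\dot a_\xi \mid \xi<\omega_2\rangle$ and a club $E$ witness $\AP_{\omega_1}$. By the ccc, we may take $E\in V$. For $i<\omega_1$, let $\dot g_{\xi,i}$ name the increasing enumeration of the first $i$ elements of the closure of $\dot a_\xi$, or the zero function on $i$ if the closure is too short. Put $\cH_\xi=\bigcup_i\cH(\dot g_{\xi,i})$, and let $\delta\in E$ and $f$ be given by Lemma \ref{l:escape}(2).

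Let $\dot d\colon\omega_1\to\delta$ name the increasing enumeration of the closure in $\delta$ of a set which witnesses approachability at $\delta$. It is forced that $\dot d$ and $f$ agree on a club, so there is a club $C\in V$ on which they are forced to agree. Given $i<\omega_1$, there are $p\neq0$ and $\xi<\delta$ with $p\Vdash\dot d\rest i=\dot g_{\xi,i}$. By Lemma \ref{l:OCA}, some $h\in\cH_\xi$ agrees with $f$ on $C\cap i$. This contradicts the choice of $f$.
\end{proof}

\section{Destruction of the tree property by a ccc forcing}\label{sec:C}

We prove Theorem C in two steps. A forcing $\A$ with finite conditions turns a large cardinal $\kappa$ into $\omega_2$ and adds functions $e_\alpha\colon\alpha\to2$, $\alpha<\kappa$, any two of which disagree at only countably many points. A ccc forcing then adds a set $Z\sub\kappa$ on which any two of them disagree at only finitely many points. The restrictions to $Z$ generate the Aronszajn tree.

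The plan of first forcing countable bounds which make a second forcing ccc goes back to Baumgartner and Shelah \cite{BS}. Our side conditions are a variant of Krueger's adequate sets \cite{Kr:adeq}, and the treatment of quotients follows Mitchell \cite{Mit} and Cox and Krueger \cite{CK}.

\subsection{Side conditions}

Fix an inaccessible $\kappa$ and a well-ordering $\lhd$ of $V_\kappa$, and let $\mathfrak A=(V_\kappa,\in,\lhd)$. Let $\cX$ be the set of countable elementary submodels of $\mathfrak A$, and let $\Lambda$ be the set of $\beta<\kappa$ such that $\cf(\beta)>\omega$ and $V_\beta\prec\mathfrak A$. If $M\in\cX$ and $\beta\in\Lambda$, then $M\cap V_\beta\in\cX\cap V_\beta$ and $\delta_{M\cap V_\beta}=\delta_M$.

Write $K\sqsubseteq M$ if $K=M\cap V_\beta$ for some $\beta\in\Lambda$. This is a partial order on $\cX$. For models in $\cX$,
\begin{equation}\label{eq:init}
K'\sqsubseteq K\in N\quad\text{implies}\quad K'\in N,
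\end{equation}
because either $K'=K$, or $K'=K\cap V_\gamma$, where $\gamma\in N$ is the least rank of an element of $K\setminus K'$.

\begin{definition}
A finite set $\cN\sub\cX$ is \emph{adequate} if for all $M,N\in\cN$,
\[
\delta_M\le\delta_N\ \text{ implies }\ M\cap N\sqsubseteq M,
\qquad
\delta_M<\delta_N\ \text{ implies }\ M\cap N\in N.
\]
A \emph{cut} of $\cN$ is a member of $\cN$ or a set $V_\beta$ with $\beta\in\Lambda$. For a cut $Y$, let
\[
\cN\rest Y=\{M\cap Y \mid M\in\cN,\ \delta_M<\delta_Y\}.
\]
\end{definition}

Note that $\delta_{V_\beta}=\omega_1$. If $M\in\cN$ and $\delta_M<\delta_Y$, then $M\cap Y\sqsubseteq M$ and $M\cap Y\in Y$. If $\delta_M\ge\delta_Y$, then $Y\in\cN$ and $M\cap Y\sqsubseteq Y$.

\begin{lemma}\label{l:adequate}
Let $Y$ be a cut of an adequate set $\cN$. Then $\cN\rest Y$ is adequate and belongs to $Y$. If $\cR\in Y$ is adequate and includes $\cN\rest Y$, then $\cN\cup\cR$ is adequate and $(\cN\cup\cR)\rest Y=\cR$.
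\end{lemma}

\begin{proof}
Let $M,N\in\cN$ with $\delta_M\le\delta_N<\delta_Y$. Since $M\cap N\sqsubseteq M$, we have $M\cap N\cap Y\sqsubseteq M\cap Y$. If $\delta_M<\delta_N$, write $N\cap Y=N\cap V_\beta$ with $\beta\in\Lambda$. Then $M\cap N\cap Y=M\cap N\cap V_\beta$ lies in $N\cap V_\beta$, by (\ref{eq:init}). So $\cN\rest Y$ is adequate. It is a finite subset of $Y$, hence an element of $Y$.

Now let $K\in\cR$ and $M\in\cN$. We have $K\in Y$, $K\sub Y$ and $\delta_K<\delta_Y$. If $\delta_M<\delta_Y$, then $K\cap M=K\cap(M\cap Y)$. Since $M\cap Y\sqsubseteq M$, the requirements for $K$ and $M$ follow from those for $K$ and $M\cap Y$, which both lie in $\cR$. If $\delta_M\ge\delta_Y$, write $M\cap Y=Y\cap V_\beta$ with $\beta\in\Lambda$. Then $K\cap M=K\cap V_\beta\sqsubseteq K$, and by (\ref{eq:init}) this set lies in $Y\cap V_\beta\sub M$. The last equality of the lemma is immediate.
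\end{proof}

We want a model $M$ to express the promise that for $\alpha,\alpha'\in M$, the functions $e_\alpha$ and $e_{\alpha'}$ agree outside $M$. The following graphs keep track of these promises.

\begin{definition}
Let $\cN$ be adequate and $\xi<\kappa$. The vertices of the graph $\Gamma^{\cN}_\xi$ are the ordinals in $(\xi,\kappa)$. Two vertices are adjacent if they both lie in some $M\in\cN$ with $\xi\notin M$. Let $\rho^{\cN}_\xi(\alpha)$ be the least element of the connected component of $\alpha$.
\end{definition}

\begin{lemma}\label{l:root}
Let $Y$ be a cut of an adequate set $\cN$, and let $\xi<\alpha$ be ordinals in $Y$.
\begin{enumerate}
\item If $M\in\cN$, $\alpha\in M$ and $\xi\notin M$, then $\delta_M<\delta_Y$.
\item $\rho^{\cN}_\xi(\alpha)=\rho^{\cN\rest Y}_\xi(\alpha)$, and this ordinal is in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $M\cap Y\sqsubseteq Y$, and $\alpha\in M\cap Y$ would give $\xi\in M$.

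(2) Let $\eta=\rho^{\cN\rest Y}_\xi(\alpha)$. Clearly $\eta\in Y$. Since $\xi\in Y$, each edge of $\Gamma^{\cN\rest Y}_\xi$ is an edge of $\Gamma^{\cN}_\xi$. So it suffices to show that $\eta$ is least in its $\Gamma^{\cN}_\xi$-component.

Consider only models $M\in\cN$ which omit $\xi$ and contain an ordinal above $\xi$, and let $m(M)$ be the least such ordinal in $M$. Say that two such models \emph{touch} if they share an ordinal above $\xi$. We have two facts.
\begin{itemize}
\item If $M$ and $M'$ touch and $\delta_M\le\delta_{M'}$, then $m(M)\in M'$. This holds because $M\cap M'\sqsubseteq M$.
\item If $\eta\in M$, then $m(M)=\eta$. Indeed, by (1), $M\cap Y\in\cN\rest Y$ and $M\cap Y\sqsubseteq M$. So $m(M)\in M\cap Y$, and the minimality of $\eta$ applies.
\end{itemize}

Suppose that $\eta$ is not least. Take a shortest sequence $M_0,\dots,M_n$ in which consecutive models touch, $\eta\in M_0$ and $m(M_n)<\eta$. Then $n\ge1$. We have $\delta_{M_0}>\delta_{M_1}$, since otherwise $\eta=m(M_0)\in M_1$ and $M_0$ could be dropped. If $0<l<n$ and $\delta_{M_{l-1}}>\delta_{M_l}$, then $\delta_{M_l}>\delta_{M_{l+1}}$, since otherwise $m(M_l)\in M_{l-1}\cap M_{l+1}$ and $M_l$ could be dropped. So the ordinals $\delta_{M_l}$ decrease, and $m(M_{l+1})\in M_l$ for all $l<n$. It follows that $\eta=m(M_0)\le\dots\le m(M_n)$, a contradiction.
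\end{proof}

\subsection{The collapse}

\begin{definition}
A condition in $\A$ is a pair $p=(\cN_p,f_p)$ such that
\begin{enumerate}
\item $\cN_p$ is adequate;
\item $f_p$ is a finite partial function from $\{(\xi,\alpha) \mid \xi<\alpha<\kappa\}$ to $2$;
\item if $f_p(\xi,\alpha)$ is defined, then $f_p(\xi,\rho^p_\xi(\alpha))$ is defined and equal to it.
\end{enumerate}
Here $\rho^p_\xi$ and $\Gamma^p_\xi$ are computed from $\cN_p$. The order is reverse inclusion in both coordinates, and $p\cup q$ is the coordinatewise union. For a cut $Y$ of $\cN_p$, let $p\rest Y=(\cN_p\rest Y,f_p\cap Y)$.
\end{definition}

We call $\xi$ a \emph{row} of $p$ if $f_p(\xi,\alpha)$ is defined for some $\alpha$. By clause (3), each component of $\Gamma^p_\xi$ carries at most one value. We may always extend $p$ by assigning this value to further points of the component. If the component carries no value, we may assign either value to its least element and to finitely many other points. Such extensions do not change any of the graphs.

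\begin{lemma}\label{l:amalg}
\leavevmode
\begin{enumerate}
\item If $p\in\A$ and $Y$ is a cut of $\cN_p$, then $p\rest Y\in\A\cap Y$. If $r\in\A\cap Y$ extends $p\rest Y$, then $p\cup r\in\A$.
\item If $N\in\cX$ and $p\in\A\cap N$, then $p+N=(\cN_p\cup\{N\},f_p)$ is a condition, and $q\rest N\le p$ for all $q\le p+N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemmas \ref{l:adequate} and \ref{l:root} show that $p\rest Y$ is a condition in $Y$. Let $s=p\cup r$. Then $\cN_s$ is adequate and $\cN_s\rest Y=\cN_r$. Also $f_s$ is a function, since $f_p\cap Y\sub f_r\sub Y$. It remains to check clause (3).

Suppose $\xi\notin Y$. Then $\xi$ is not a row of $r$. Moreover $\Gamma^s_\xi=\Gamma^p_\xi$. Indeed, if $Y=V_\beta$, the models of $r$ contain no ordinals above $\xi$. If $Y\in\cN_p$, all edges due to the models of $r$ are already due to $Y$.

Suppose $\xi\in Y$. By Lemma \ref{l:root}, $\rho^s_\xi$ and $\rho^r_\xi$ agree on $Y$, which takes care of the entries of $f_r$. Let $f_p(\xi,\alpha)$ be defined. All new edges lie within $Y$. So if the $\Gamma^p_\xi$-component of $\alpha$ misses $Y$, it is also a component of $\Gamma^s_\xi$, and there is nothing to prove. Otherwise $\eta=\rho^p_\xi(\alpha)$ is in $Y$ by Lemma \ref{l:root}, and
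\[
f_p(\xi,\alpha)=f_p(\xi,\eta)=f_r(\xi,\eta)=f_r(\xi,\rho^r_\xi(\eta))=f_s(\xi,\rho^s_\xi(\alpha)).
\]

(2) Adequacy is clear. All rows of $p$ are in $N$, so adding $N$ does not change their graphs. The last assertion is immediate.
\end{proof}

\begin{lemma}\label{l:cardinals}
$\A$ is proper and $\kappa$-cc, and it forces $\kappa=\omega_2$. For $\beta\in\Lambda$, $\A_\beta=\A\cap V_\beta$ is a regular suborder of $\A$. If $G_\beta$ is $\A_\beta$-generic, the quotient $\A/G_\beta$ is $\{q\in\A \mid q\rest V_\beta\in G_\beta\}$.
\end{lemma}

\begin{proof}
If $N^*\prec H(\theta)$ is countable, $\mathfrak A,p\in N^*$ and $N=N^*\cap V_\kappa$, then $p+N$ is $N^*$-generic by Lemma \ref{l:amalg}. So $\A$ is proper.

The map $q\mapsto q\rest V_\beta$ preserves the order and is the identity on $\A_\beta$. Together with Lemma \ref{l:amalg}(1), this shows that $s\in\A_\beta$ is compatible with $q$ exactly when it is compatible with $q\rest V_\beta$ in $\A_\beta$. The statements about $\A_\beta$ follow. If $A$ is a maximal antichain of $\A$, then $A\cap V_\beta$ is maximal in $\A_\beta$ for some $\beta\in\Lambda$, and so $A\sub V_\beta$. This gives the $\kappa$-cc.

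Finally, let $\gamma<\kappa$ and consider the models $M$ which occur in the generic filter and contain $\gamma$. The countable sets $M\cap\gamma$ cover $\gamma$, and by adequacy they are linearly ordered by inclusion. So $|\gamma|\le\omega_1$ in the extension.
\end{proof}

\begin{lemma}\label{l:approx}
Let $G$ be $\A$-generic, $\beta\in\Lambda$ and $G_\beta=G\cap V_\beta$. If $d\in V[G]$ is a set of ordinals and $d\cap z\in V[G_\beta]$ for all countable $z\in V$, then $d\in V[G_\beta]$.
\end{lemma}

\begin{proof}
Suppose $p$ forces that $\dot d$ is a counterexample. Let $N^*\prec H(\theta)$ be countable with $\mathfrak A,p,\dot d,\beta\in N^*$, and let $N=N^*\cap V_\kappa$. Choose $q\le p+N$ and an $\A_\beta$-name $\tau$ with $q\Vdash\dot d\cap N^*=\tau$. Let $G$ be generic with $q\cup(q\rest N)\in G$.

The condition $q\rest N$ extends $p$, so it forces in $\A/G_\beta$ that $\dot d\notin V[G_\beta]$. Hence there are an ordinal $\alpha$ and $r_0,r_1\le q\rest N$ in $\A/G_\beta$ with $r_0\Vdash_{\A}\alpha\notin\dot d$ and $r_1\Vdash_{\A}\alpha\in\dot d$. Since $N^*[G]\prec H(\theta)^{V[G]}$ and $N^*[G]\cap V=N^*$, we may take $\alpha,r_0,r_1\in N^*$.

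For $k<2$, $q\cup r_k$ is a condition. Its restriction to $V_\beta$ is $(q\rest V_\beta)\cup(r_k\rest V_\beta)$, which lies in $G_\beta$ because both parts do. So $q\cup r_k\in\A/G_\beta$. For $k=0$ this gives $\alpha\notin\tau^{G_\beta}$, and for $k=1$ it gives $\alpha\in\tau^{G_\beta}$, a contradiction.
\end{proof}

\begin{theorem}\label{th:compact}
If $\kappa$ is supercompact, then $\A$ forces $\GMP$. If $\kappa$ is weakly compact, then $\A$ forces $\TP(\omega_2)$.
\end{theorem}

\begin{proof}
Let $\kappa$ be supercompact and $G$ be generic. For a large $\theta$, take $X\prec H(\theta)$ and $\beta$ as in Fact \ref{f:basic}(4), where $X$ contains $\mathfrak A$ and a name for any given parameter. Then $\beta\in\Lambda$. Since $X$ collapses to $H(\bar\theta)$, it is closed under countable sequences, and for $x\in X$ each subset of $x\cap X$ has the form $y\cap X$ with $y\in X$. By the $\kappa$-cc, each antichain of $\A$ which belongs to $X$ is included in $\A_\beta$. So $X[G]\cap V=X$. Also $X[G]\prec H(\theta)^{V[G]}$ and $|X[G]|=\omega_1\sub X[G]$. By Remark \ref{r:routine}(2), it suffices to show that $X[G]$ is $\omega_1$-guessing.

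Let $d$ be an $(\omega_1,X[G])$-approximated subset of an ordinal $\lambda\in X$. If $z\in V$ is a countable subset of $\lambda\cap X$, then $z\in X$, so $d\cap z$ has a name in $X$. For $\alpha\in z$, membership of $\alpha$ in this name is decided by a maximal antichain included in $\A_\beta$. Thus $d\cap z\in V[G_\beta]$. By Lemma \ref{l:approx}, $d\cap X\in V[G_\beta]$. So there is $\tau\sub(\A\times\lambda)\cap X$ in $V$ such that
\[
d\cap X=\{\alpha \mid (\exists p\in G)\,(p,\alpha)\in\tau\}.
\]
Write $\tau=\sigma\cap X$ with $\sigma\in X$, and let $e=\{\alpha<\lambda \mid (\exists p\in G)\,(p,\alpha)\in\sigma\}$. Then $e\in X[G]$, and $e\cap X=d\cap X$ by elementarity.

Now let $\kappa$ be weakly compact, and suppose $p$ forces that $\dot T$ is a $\kappa$-Aronszajn tree whose level $\alpha$ is a subset of $\{\alpha\}\times\omega_1$. By the $\kappa$-cc we may take $\dot T\sub V_\kappa$. By $\Pi^1_1$-indescribability, there is an inaccessible $\beta\in\Lambda$ such that $p\in\A_\beta$, $\dot T\cap V_\beta$ is an $\A_\beta$-name for $\dot T\rest\beta$, and $p$ forces in $\A_\beta$ that this tree has no cofinal branch. Let $G\ni p$ be generic, and let $d$ be the set of predecessors of a node on level $\beta$. For countable $z\in V$, the set $d\cap z$ is determined by $z$ and a node of $T\rest\beta$, so it lies in $V[G_\beta]$. Coding pairs by ordinals, we get $d\in V[G_\beta]$ from Lemma \ref{l:approx}, a contradiction.
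\end{proof}

\subsection{Adding the tree}

In this subsection $\kappa$ only needs to be inaccessible. Let $G$ be $\A$-generic. For $\alpha<\kappa$, define $e_\alpha\colon\alpha\to2$ by $e_\alpha(\xi)=f_p(\xi,\alpha)$, for any $p\in G$ for which this is defined. For a finite $a\sub\kappa$, let
\[
\Delta(a)=\{\xi \mid e_\alpha(\xi)\neq e_{\alpha'}(\xi)\text{ for some }\alpha,\alpha'\in a\text{ above }\xi\}.
\]
By clause (3) in the definition of $\A$,
\begin{equation}\label{eq:Delta}
\text{if }p\in G,\ M\in\cN_p\text{ and }a\sub M,\text{ then }\Delta(a)\sub M.
\end{equation}

In $V[G]$, let $\P$ be the usual forcing for adding a set almost disjoint from all the sets $\Delta(a)$. Its conditions are the pairs $(u,a)$ of finite subsets of $\kappa$, and
\[
(u',a')\le(u,a)\quad\text{if}\quad u'\supseteq u,\quad a'\supseteq a\quad\text{and}\quad(u'\setminus u)\cap\Delta(a)=\emptyset.
\]

\begin{lemma}\label{l:ccc}
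$\P$ is ccc in $V[G]$.
\end{lemma}

\begin{proof}
Let $p$ force that $\dot A$ is an antichain of $\dot\P$. Let $N^*\prec H(\theta)$ be countable with $\mathfrak A,p,\dot A\in N^*$, and let $N=N^*\cap V_\kappa$. We show that $p+N$ forces $\dot A\sub N$. So suppose that $q\le p+N$ forces $(u,a)\in\dot A$.

Let $R$ be the set of rows of $q$ which lie in $N$, and let $y=(q\rest N,\,u\cap N,\,a\cap N,\,R)$. Then $y\in N$. By the elementarity of $N^*$, there are $r,N',u',a'\in N$ such that
\[
r\le q\rest N,\qquad r\Vdash(u',a')\in\dot A,\qquad y\in N'\in\cN_r,\qquad u'\cap N'=u\cap N,
\]
since $q\cup(q\rest N)$, $N$, $u$ and $a$ have these properties. Let $s=q\cup r$. The set $u\setminus u'$ is disjoint from $N$, and $a'\sub N$. So by (\ref{eq:Delta}), $s$ forces $(u\setminus u')\cap\Delta(a')=\emptyset$.

Fix $\xi\in u'\setminus u$. Then $\xi\in N\setminus N'$. We claim that at most one component of $\Gamma^s_\xi$ both meets $a$ and carries a value. Since $R\sub N'$, $\xi$ is not a row of $q$. So every component which carries a value meets $N$. Let $\alpha\in a$ lie in such a component. If $\alpha\in N$, then $\alpha\in N'$. Otherwise, follow a path from $\alpha$ until it first enters $N$, at an ordinal $\eta$. The last edge is due to some $M\in\cN_q$ with $\xi\notin M$, because the models of $r$ are subsets of $N$. By Lemma \ref{l:root}(1), $M\cap N\in\cN_q\rest N$, and hence $\eta\in M\cap N\sub N'$. In both cases the component meets $N'$. But $N'\in\cN_s$ omits $\xi$, so at most one component meets $N'$. This proves the claim.

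We can therefore extend $s$ to a condition $s^*$ such that for each $\xi\in u'\setminus u$, the values $f_{s^*}(\xi,\alpha)$, for $\alpha\in a$ above $\xi$, are all defined and equal. Then $s^*$ forces that $(u\cup u',a\cup a')$ extends both $(u,a)$ and $(u',a')$. It also forces that these two conditions lie in the antichain $\dot A$. Hence $(u,a)=(u',a')\in N$.
\end{proof}

\begin{theorem}\label{th:tree}
Forcing with $\P$ over $V[G]$ adds an $\omega_2$-Aronszajn tree.
\end{theorem}

\begin{proof}
By Lemma \ref{l:ccc}, $\kappa$ remains $\omega_2$. Let $Z$ be the union of the first coordinates of the $\P$-generic filter, and let
\[
x_\alpha=\{\xi\in Z\cap\alpha \mid e_\alpha(\xi)=1\}.
\]
If $\alpha'<\alpha$ are in $a$, then $(u,a)$ forces that $x_{\alpha'}$ and $x_\alpha\cap\alpha'$ agree outside $u$. Let $T$ consist of the pairs $(\alpha,x)$ such that $\alpha<\kappa$, $x\sub\alpha$ and $x\mathbin{\triangle}x_\alpha$ is finite. Put $(\alpha',x')<_T(\alpha,x)$ if $\alpha'<\alpha$ and $x'=x\cap\alpha'$. Then $T$ is a tree of height $\omega_2$ whose levels have size at most $\omega_1$.

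Suppose $T$ has a cofinal branch. Then there is $x\sub\kappa$ such that $(x\cap\alpha)\mathbin{\triangle}x_\alpha$ is finite for all $\alpha$. By Fodor's lemma, this finite set is the same for all $\alpha$ in an unbounded set $I\sub\kappa$. Hence
\begin{equation}\label{eq:branch}
x_{\alpha'}=x_\alpha\cap\alpha'\quad\text{for all }\alpha'<\alpha\text{ in }I.
\end{equation}

Work in $V$, and fix a condition in $\A*\dot\P$ which forces that $\dot I$ is unbounded and satisfies (\ref{eq:branch}). Let $W$ be the set of all $(q,u,a,\alpha)$ such that $\alpha\in a$, and $(q,(u,a))$ extends the fixed condition and forces $\alpha\in\dot I$. Choose $\beta\in\Lambda$ with $(V_\beta,\in,W\cap V_\beta)\prec(V_\kappa,\in,W)$, and then choose $(q,u,a,\alpha)\in W$ with $\alpha\ge\beta$. Let $\gamma<\beta$ be so large that $q\rest V_\beta\in V_\gamma$, $(u\cup a)\cap\beta\sub\gamma$, and $q$ has no rows in $[\gamma,\beta)$. By elementarity there is $(r,u',a',\alpha')\in W\cap V_\beta$ such that
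\[
r\le q\rest V_\beta,\qquad u'\cap\gamma=u\cap\beta,\qquad\alpha'\ge\gamma+\omega,
\]
since $(q\cup(q\rest V_\beta),u,a,\alpha)$ has these properties. Let $s=q\cup r$, and pick $\zeta\in[\gamma,\gamma+\omega)$ which is not a row of $s$.

Let $\xi\in(u'\setminus u)\cup\{\zeta\}$, so that $\gamma\le\xi<\beta$. The models of $q$ contain no ordinals in $(\xi,\beta)$, and the models of $r$ contain none in $[\beta,\kappa)$. So each component of $\Gamma^s_\xi$ lies within one of these two intervals. The components within $[\beta,\kappa)$ carry no value, and they contain all elements of $a$ above $\xi$. For $\xi=\zeta$, no component carries a value. We can therefore extend $s$ to a condition $s^*$ such that
\begin{itemize}
\item $f_{s^*}(\xi,\eta)=1$ for all $\xi\in(u'\setminus u)\cup\{\zeta\}$ and all $\eta\in a$ above $\xi$;
\item $f_{s^*}(\zeta,\eta)=0$ for all $\eta\in a'$ above $\zeta$.
\end{itemize}
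Since $u\setminus u'$ lies above $a'$, it is disjoint from $\Delta(a')$. So $s^*$ forces that $t=(u\cup u'\cup\{\zeta\},a\cup a')$ extends both $(u,a)$ and $(u',a')$. The condition $(s^*,t)$ forces that $\alpha',\alpha\in\dot I$ and $\zeta\in\dot x_\alpha\setminus\dot x_{\alpha'}$. As $\zeta<\alpha'<\alpha$, this contradicts (\ref{eq:branch}).
\end{proof}

Theorem C follows from Theorem \ref{th:compact}, Lemma \ref{l:ccc} and Theorem \ref{th:tree}.

\section{Open questions}\label{sec:open}

\begin{enumerate}
\item Does $\MM$ imply that $\TP(\omega_2)$ holds in every ccc extension? By Theorem C, $\GMP$ does not, and by Theorem \ref{th:AP} a counterexample cannot be special. We also leave open the weaker question, recorded in \cite{LS}, of whether $\TP(\omega_2)$ can be indestructible by all ccc forcings in some model.

\medskip

\item Can $\MM$ be weakened to $\PFA$ in Theorem \ref{th:MM}? Our proof needs $\PFA$ together with the conclusion of Lemma \ref{l:chang}.

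\medskip

\item Is $\GMP$ preserved by measure algebras, or by all $\sigma$-linked forcings? The proof of Theorem \ref{th:centered} uses that each $U_i$ is closed under meets.
\end{enumerate}

\end{document}
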